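\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assertion}[theorem]{Assertion}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{step}{Step}

\newcommand{\mtb}{\overline{tb}}
\newcommand{\msl}{\overline{sl}}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}

\title{Braid index and arc index of satellite knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give sharp lower bounds for the braid index $b$ and the arc index $\alpha$ of a satellite knot. If $S$ has companion $K$ and winding number $w$, then $b(S)-1\geq w(b(K)-1)$ and $\alpha(S)-2\geq w(\alpha(K)-2)$. For patterns which are closed braids, we determine all possible values of $b(S)-w\,b(K)$. In particular, the formula $b(S)=w\,b(K)$, published by Williams in 1992, is false. Both the bounds and the examples come from an idea of Yasui, which is to view the satellite on the boundary of a Stein handlebody where its companion is unknotted.
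\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
The braid index $b(K)$ of a knot $K$ in $S^3$ is the least number of strands of a braid whose closure is $K$. The arc index $\alpha(K)$ is the least size of a grid diagram of $K$. A basic problem about any such measure of complexity is to bound its value on a satellite from below in terms of the companion. Schubert \cite{Sch} solved this problem for the bridge number. For the braid index and the arc index, the difficulty is that a minimal presentation of a satellite need not display its companion torus in any simple way.

The problem has been studied by Williams \cite{W}, Birman and Menasco \cite{BM}, Nutt \cite{Nu}, and Lee and Takioka \cite{LT}, among others. The general formulas in \cite{BM} rest on standard positions for essential tori, and Ng \cite{Ng} found tori which are missing from the geometric description given there. One case has long been regarded as settled. Call $S$ a \textit{generalized $w$-cable} of $K$ if its pattern is a closed braid on $w$ strands.

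\begin{assertion}[Williams \cite{W}, cf.\ \cite{BM}]\label{williams}
If $S$ is a generalized $w$-cable of a non-trivial knot $K$, then $b(S)=w\,b(K)$.
\end{assertion}

We will see that even this is false. In this paper we find the optimal bounds in terms of the winding number. They hold for all companions and all patterns.

\begin{theorem}\label{thm:bound}
Let $S$ be a satellite knot with companion $K$ and winding number $w\geq 1$. Then
\[
b(S)\geq w\bigl(b(K)-1\bigr)+1\qquad\text{and}\qquad \alpha(S)\geq w\bigl(\alpha(K)-2\bigr)+2 .
\]
\end{theorem}

A generalized $w$-cable always satisfies $b(S)\leq w\,b(K)$. We thus obtain the following replacement for Assertion~\ref{williams}.

\begin{corollary}\label{cor:ceil}
If $S$ is a generalized $w$-cable of $K$, then $b(K)=\lceil b(S)/w\rceil$.
\end{corollary}

Nothing more can be said in general, because every value permitted by this corollary occurs.

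\begin{theorem}\label{thm:example}
Let $w\geq 2$. There are infinitely many non-trivial knots $K$ with the following properties.
\begin{enumerate}
\item For each $d\in\{1,\dots,w\}$, some generalized $w$-cable $S$ of $K$ has $b(S)=w(b(K)-1)+d$.
\item The $(w,-1)$-cable of $K$ attains equality in both inequalities of Theorem~\ref{thm:bound}.
\end{enumerate}
\end{theorem}

For instance, there are pretzel knots $K$ whose $(2,-1)$-cable has braid index $2b(K)-1$. Williams's formula does hold for ordinary cables in a range of slopes, see Corollary~\ref{cor:window}.

By work of Dynnikov and Prasolov \cite{DP}, both indices are determined by the Legendrian representatives of a knot and of its mirror image. Yasui \cite{Y} constructed Legendrian cables with unexpectedly large Thurston--Bennequin number. His idea was to regard the cable as a knot on the boundary of a Stein handlebody, inside which the companion is an unknot. The adjunction inequality then shows that the resulting representative is optimal. Our examples are obtained by his construction. To prove Theorem~\ref{thm:bound}, we run the idea in the opposite direction. Starting from an \textit{arbitrary} Legendrian satellite, we move it to the boundary of a Stein handlebody in which its companion is an unknot. We do the same for the mirror image, and apply the adjunction inequality to the connected sum of the two.

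The study of Legendrian satellites through the contact structure on the companion solid torus is due to Etnyre and Honda \cite{EH2}, see also \cite{CEM}. Yasui's examples have been examined further by McCullough \cite{Mc} and by Conway, Etnyre and Tosun \cite{CET}. As far as we know, Theorem~\ref{thm:bound} is new, and the conflict between those examples and Assertion~\ref{williams} has not been noticed. Our method gives no information when the winding number is zero (see Question~\ref{question}).

\section{Stein handlebodies and notation}
In this section we fix notation and state the results which we use. All knots are oriented, and $U$ denotes the unknot. For a knot $K$, we write $K^*$ for its mirror image with the reversed orientation. Recall that $K\#K^*$ is slice.

\subsection{Legendrian knots}
Let $tb(\cK)$ and $r(\cK)$ be the Thurston--Bennequin number and the rotation number of a Legendrian knot $\cK$ in the standard tight contact structure on $S^3$, and put $sl(\cK)=tb(\cK)-r(\cK)$. The maxima of $tb$ and $sl$ over the Legendrian representatives of $K$ are denoted by $\mtb(K)$ and $\msl(K)$. Neither depends on the orientation of $K$. By Bennequin \cite{Be}, $\msl(K)$ is also the maximum of $e(\gamma)-n$ over all $n$-braids $\gamma$ with closure $K$, where $e$ is the exponent sum. The next theorem contains the generalized Jones conjecture, which was also proved in \cite{LaM}.

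\begin{theorem}[Dynnikov and Prasolov \cite{DP}]\label{thm:DP}
For every knot $K$,
\[
\msl(K)+\msl(K^*)=-2b(K)\qquad\text{and}\qquad \mtb(K)+\mtb(K^*)=-\alpha(K).
\]
\end{theorem}
Note that $\alpha(K)\geq 2$ for every $K$.

\subsection{Stein handlebodies}
Attaching a 2-handle to a compact Stein surface along a Legendrian knot, with framing one less than the contact framing, gives another Stein surface. So does attaching a 1-handle (\cite{E1}, \cite{Go}).

By a \textit{marked Stein handlebody} $(X,B)$ we mean a compact Stein surface $X$ which is smoothly obtained from a 4-ball $B$ by attaching 2-handles. Let $\cK$ be a Legendrian knot in $\partial X$ which lies in $\partial B\cap\partial X$. It then has a knot type in $\partial B\cong S^3$. We define $tb_B(\cK)$ by comparing the contact framing with the Seifert framing in $\partial B$. The contact plane field is isomorphic to $\det_{\mathbb C}TX|_{\partial X}$, and we define $r_B(\cK)$ using a trivialization of $\det_{\mathbb C}TX$ over $B$.

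We need the adjunction inequality of Lisca and Mati\'c \cite{LM1}, \cite{LM2} and Akbulut and Matveyev \cite{AM}, with blow-ups allowed.

\begin{theorem}\label{thm:adj}
Let $(X,B)$ and $\cK$ be as above, and let $m,w\geq0$. Suppose that $\cK$ bounds a smoothly embedded, connected, oriented surface $F$ of genus $g$ in $B\#m\CPb$ whose algebraic intersection with each of the $m$ exceptional spheres is $\pm w$. Then
\[
tb_B(\cK)+|r_B(\cK)|\leq 2g-1+m\,w(w-1).
\]
\end{theorem}
\begin{proof}
Connected sum with a right-handed Legendrian trefoil with $(tb,r)=(1,0)$ raises $tb_B$ by two and $g$ by one. So we may assume $g\geq1$. Attach a Stein 2-handle along $\cK$, and embed the result in a minimal K\"ahler surface $Z$ with $b_2^+>1$, as in \cite{LM1}. The union $\widehat F$ of $F$ and the core of the handle lies in $Z\#m\CPb$. It satisfies
\[
\widehat F\cdot\widehat F=tb_B(\cK)-1-mw^2,\qquad |\langle c_1(Z),\widehat F\rangle|=|r_B(\cK)|,
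\]
where the second equality is Gompf's formula \cite{Go}. The manifold $Z\#m\CPb$ has Seiberg--Witten simple type, and all classes $\pm c_1(Z)\pm E_1\pm\dots\pm E_m$ are basic \cite{FS}. Here $E_1,\dots,E_m$ are the exceptional classes. For a suitable choice of signs, the adjunction inequality (\cite{MST}, and \cite{OS} for negative self-intersection) reads
\[
tb_B(\cK)-1-mw^2+|r_B(\cK)|+mw\leq 2g-2. \qedhere
\]
\end{proof}

\subsection{Solid tori and satellites}
Let $V=S^1\times D^2$, with longitude $\lambda$ and meridian $\mu$. The curve $a\lambda+c\mu$ on $\partial V$ has \textit{slope} $c/a$. The slope of a tight contact structure on $V$ with convex boundary is that of its dividing curves, and it is always finite. With this convention, the slope of a standard neighborhood of a Legendrian knot is its contact framing. The following facts are part of the classification of tight contact structures on solid tori and lens spaces.

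\begin{theorem}[Giroux \cite{Gi}, Honda \cite{Ho}]\label{thm:GH}\mbox{}
\begin{enumerate}
\item A tight solid torus of slope $s$ contains a Legendrian knot, smoothly isotopic to the core, with contact framing $\lfloor s\rfloor$.
\item Let $s'\in(-1,0)$ be rational, and let $s$ be the smallest rational number joined to $s'$ by an edge of the Farey graph. Every tight contact structure on $V$ with two dividing curves of slope $s$ extends to a tight contact structure on the Dehn filling of $V$ with slope $s'$.
\item Let $X$ be a linear plumbing of disk bundles over spheres, with all Euler numbers at most $-2$. Every tight contact structure on $\partial X$ is induced by a Stein structure on $X$.
\end{enumerate}
\end{theorem}

A \textit{pattern} is a knot $P\subset V$, and its \textit{winding number} $w\geq 0$ is given by $[P]=w[\lambda]$. Identify $V$ with a tubular neighborhood of a knot $K$ so that $\lambda$ becomes the $k$-framing. We denote the image of $P$ by $P_k(K)$, and write $P(K)=P_0(K)$. Thus $P_{k+1}(U)$ is obtained from $P_k(U)$ by one right-handed full twist along a meridian disk.

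Let $P^*$ be obtained from $P$ by reflecting the $S^1$ factor of $V$ and then reversing the orientation of the knot. It also has winding number $w$, and
\[
P_k(K)^*=P^*_{-k}(K^*).
\]
If $P$ is the closure of a braid $\beta$, then $P^*$ is the closure of $\beta^{-1}$. The $(p,q)$-cable $C_{p,q}(K)$ is the case $\beta=(\sigma_1\cdots\sigma_{p-1})^q$.

\section{The method}\label{sec:method}
Let $P$ be a pattern with winding number $w\geq1$, and let $\cS$ be any Legendrian representative of $P(K)$ in $S^3$. We unknot its companion in two steps.

\begin{step}\label{step1}
Choose a tubular neighborhood $N$ of a copy of $K$ which contains $\cS$ as the pattern $P$, and perturb $\partial N$ to be convex. Let $s$ be the slope of $N$ with respect to the Seifert longitude $\lambda$, and put $t=\lfloor s\rfloor$. By Theorem~\ref{thm:GH}(1), $N$ contains a Legendrian core $\cK$ with $tb(\cK)=t$. We orient it as a representative of $K$. With respect to the new longitude $\lambda'=\lambda+(t+1)\mu$, the slope of $N$ lies in $[-1,0)$, and the contact framing of $\cK$ is $-1$.
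\end{step}

\begin{step}\label{step2}
Discard the exterior of $N$, and embed $N$ in the boundary of a marked Stein handlebody by the next lemma, using the longitude $\lambda'$.
\end{step}

\begin{lemma}\label{lem:embed}
Let $N$ be a tight solid torus with convex boundary whose slope with respect to a longitude $\lambda'$ lies in $[-1,0)$. There are a marked Stein handlebody $(X,B)$ and a contact embedding of $N$ into $\partial X$ with the following property. The image is an unknotted solid torus in $\partial B$, disjoint from the 2-handles, and $\lambda'$ is its Seifert longitude.
\end{lemma}
\begin{proof}
Suppose first that $\partial N$ has more than two dividing curves. A convex meridian disk then provides a bypass. It cuts off a collar of $\partial N$ and leaves a solid torus $N_0$ with the same slope and two fewer dividing curves. Such a collar embeds in an invariant neighborhood of $\partial N_0$, since it is obtained by folding (\cite[Section 5.3]{Ho}). So $N$ embeds in a copy of $N_0$, preserving the core and the longitude. By induction, we may assume that there are two dividing curves.

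Let $s_0\in[-1,0)$ be the slope. Let $s_1$ be the largest rational number which is at most $0$ and is joined to $s_0$ by a Farey edge, and let $s'\in(s_0,s_1)$ be the mediant of $s_0$ and $s_1$. Then $s'\in(-1,0)$, and $s_0$ is the smallest Farey neighbor of $s'$. By Theorem~\ref{thm:GH}(2), the contact structure extends to a tight one on the Dehn filling $Y$ of $N$ with slope $s'$.

Regard $N$ as the exterior of an unknot $c$ in $\partial B=S^3$, with $\lambda'$ a meridian of $c$. Then $Y$ is the $1/s'$-surgery along $c$. Since $1/s'<-1$, it has a continued fraction expansion with all entries at most $-2$. Attach 2-handles to $B$ along the corresponding chain of unknots, placed inside the solid torus $\partial B\setminus N$. This gives a linear plumbing $X$ with $\partial X=Y$, in which $N$ is disjoint from the 2-handles. By Theorem~\ref{thm:GH}(3), our contact structure on $Y$ is induced by a Stein structure on $X$.
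\end{proof}

\begin{remark}
We cannot simply re-embed $N$ as an unknotted solid torus in the standard contact $S^3$, because not every tight solid torus admits such an embedding. The 2-handles remove this obstruction, and they do not affect the adjunction inequality.
\end{remark}

The result of the two steps is the following.

\begin{proposition}\label{prop:move}
For every Legendrian representative $\cS$ of $P(K)$, there are a Legendrian representative $\cK$ of $K$, a marked Stein handlebody $(X,B)$, and a Legendrian knot $\widetilde\cS\subset\partial B\cap\partial X$ with the following properties. Put $k=-tb(\cK)-1$. Then the knot type of $\widetilde\cS$ in $\partial B$ is $P_k(U)$, and
\[
tb_B(\widetilde\cS)=tb(\cS)+kw^2,\qquad r_B(\widetilde\cS)=r(\cS)-w\,r(\cK).
\]
\end{proposition}
\begin{proof}
Let $\widetilde\cS$ and $\widetilde\cK$ be the images of $\cS$ and $\cK$ under the embedding of Step~\ref{step2}. Since $\lambda=\lambda'+k\mu$, the knot type of $\widetilde\cS$ is $P_k(U)$. The knot $\widetilde\cK$ is an unknot in $\partial B$ with $tb_B(\widetilde\cK)=-1$. It bounds a disk in $B$, so Theorem~\ref{thm:adj} gives $r_B(\widetilde\cK)=0$.

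The knot $\cS$ is homologous to $w\cK$ in $N$. Hence $tb(\cS)-w^2\,tb(\cK)$ does not depend on the longitude of $N$ used to compute linking numbers. Similarly, $r(\cS)-w\,r(\cK)$ does not depend on the trivialization of the contact planes over $N$. Computing these two quantities in $S^3$ and in $\partial X$ gives the formulas.
\end{proof}

The knot type $P_k(U)$ depends on $P$ and on $\cS$, and we know nothing about its genus. We cancel it against the mirror image.

\begin{proposition}\label{prop:pair}
Let $\cS$ and $\cS'$ be Legendrian representatives of $P(K)$ and $P(K)^*$. There are Legendrian representatives $\cK$ of $K$ and $\cK'$ of $K^*$ such that
\begin{multline*}
tb(\cS)+tb(\cS')+\bigl|r(\cS)+r(\cS')-w\,r(\cK)-w\,r(\cK')\bigr|\\
\leq w\bigl(tb(\cK)+tb(\cK')+2\bigr)-2 .
\end{multline*}
\end{proposition}
\begin{proof}
Apply Proposition~\ref{prop:move} to $\cS$, and to $\cS'$ regarded as a representative of $P^*(K^*)$. We obtain $\cK$, $k$, $(X,B)$, $\widetilde\cS$ and $\cK'$, $k'$, $(X',B')$, $\widetilde\cS'$. Put
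\[
m=k+k'=-\bigl(tb(\cK)+tb(\cK')+2\bigr).
\]
By Theorem~\ref{thm:DP}, $m\geq\alpha(K)-2\geq0$.

Join $X$ and $X'$ by a Stein 1-handle with feet on $\widetilde\cS$ and $\widetilde\cS'$. This gives a marked Stein handlebody $(X\natural X',B\natural B')$, whose boundary contains the Legendrian connected sum $\mathcal{J}=\widetilde\cS\#\widetilde\cS'$. By the connected sum formulas \cite{EH1} and Proposition~\ref{prop:move},
\begin{align*}
tb_{B\natural B'}(\mathcal J)&=tb(\cS)+tb(\cS')+mw^2+1,\\
r_{B\natural B'}(\mathcal J)&=r(\cS)+r(\cS')-w\,r(\cK)-w\,r(\cK').
\end{align*}

The knot type of $\mathcal J$ is $P_k(U)\#P^*_{k'}(U)=P_k(U)\#P_{-k'}(U)^*$. It is obtained from the slice knot $P_{-k'}(U)\#P_{-k'}(U)^*$ by $m$ right-handed full twists along a disk which the knot meets algebraically $w$ times. Each twist is realized by an annulus in $(S^3\times[0,1])\#\CPb$ which meets the exceptional sphere algebraically $\pm w$ times. Therefore $\mathcal J$ bounds a disk in $(B\natural B')\#m\CPb$ as in Theorem~\ref{thm:adj}, and
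\[
tb(\cS)+tb(\cS')+mw^2+1+|r_{B\natural B'}(\mathcal J)|\leq -1+m\,w(w-1).
\]
The terms $mw^2$ cancel, and the claim follows from the definition of $m$.
\end{proof}

We are ready to prove the lower bounds.

\begin{proof}[Proof of Theorem~\ref{thm:bound}]
Write $S=P(K)$. First choose $\cS$ and $\cS'$ to maximize $tb$. Dropping the absolute value term in Proposition~\ref{prop:pair} and applying Theorem~\ref{thm:DP} on both sides, we get
\[
-\alpha(S)\leq w\bigl(\mtb(K)+\mtb(K^*)+2\bigr)-2=-w\bigl(\alpha(K)-2\bigr)-2 .
\]
Next choose $\cS$ and $\cS'$ to maximize $sl$. Using $|x|\geq -x$ in Proposition~\ref{prop:pair}, we get
\[
sl(\cS)+sl(\cS')\leq w\bigl(sl(\cK)+sl(\cK')+2\bigr)-2 .
\]
By Theorem~\ref{thm:DP}, the left side is $-2b(S)$, and the right side is at most $-2w(b(K)-1)-2$.
\end{proof}

\section{Example}\label{sec:example}
We now turn to generalized cables and prove Theorem~\ref{thm:example}. In this section, $P$ is the closure of a braid $\beta$ on $w\geq2$ strands, and $\Delta^2$ is the right-handed full twist on $w$ strands. We assume that $P$ is connected.

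\subsection{The standard braid}
Let $\gamma$ be an $n$-braid with closure $K$. Take $w$ parallel copies of each strand of $\gamma$, and insert $\beta\Delta^{-2e(\gamma)}$. The result is a $wn$-braid with closure $P(K)$. Its exponent sum is
\[
w^2e(\gamma)-w(w-1)e(\gamma)+e(\beta)=w\,e(\gamma)+e(\beta).
\]
Hence
\begin{equation}\label{eq:standard}
b(P(K))\leq w\,b(K)\qquad\text{and}\qquad \msl(P(K))\geq w\,\msl(K)+e(\beta).
\end{equation}
The first inequality and Theorem~\ref{thm:bound} prove Corollary~\ref{cor:ceil}. The method of Section~\ref{sec:method} shows that the second inequality is an equality when $\beta$ is sufficiently positive.

\begin{lemma}\label{lem:positive}
Suppose that $\beta\Delta^{2k}$ is a positive braid for $k=-\mtb(K)-1$. Then $\msl(P(K))=w\,\msl(K)+e(\beta)$.
\end{lemma}
\begin{proof}
Apply Proposition~\ref{prop:move} to a representative $\cS$ of $P(K)$. The resulting integer $k=-tb(\cK)-1$ is at least $-\mtb(K)-1$. So $P_k(U)$ is the closure of a positive braid $\beta\Delta^{2k}$, and it has a Seifert surface of genus $g$ with $2g-1=e(\beta)+kw(w-1)-w$. Theorem~\ref{thm:adj} gives
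\[
tb(\cS)+kw^2-r(\cS)+w\,r(\cK)\leq e(\beta)+kw(w-1)-w .
\]
Since $-k-1=tb(\cK)$, this says that $sl(\cS)\leq w\,sl(\cK)+e(\beta)$. Together with \eqref{eq:standard}, this proves the lemma.
\end{proof}

We recover Williams's formula for cables whose slope lies in an interval of length $\alpha(K)-2$.

\begin{corollary}\label{cor:window}
If $\mtb(K)+1<q/p<-\mtb(K^*)-1$, then $b(C_{p,q}(K))=p\,b(K)$.
\end{corollary}
\begin{proof}
The two inequalities say that Lemma~\ref{lem:positive} applies to $C_{p,q}(K)$ and to $C_{p,q}(K)^*=C_{p,-q}(K^*)$. Add the two formulas and use Theorem~\ref{thm:DP}.
\end{proof}

\subsection{The companions}
The construction in this subsection is Yasui's \cite{Y}. We include the argument, since we need it for patterns other than cables.

Consider the pretzel knots of type $(3,-3,2j+1)$ for $j\in\mathbb Z$. They have determinant $9$, so they are non-trivial. By the classification of pretzel knots, each knot type occurs for only finitely many $j$. Each of them is a band sum of a two-component unlink, the band being the third column. Let $\eta$ be a circle linking this band once in the knot with $j=0$. The whole family is obtained from that knot by the surgeries along $\eta$ with coefficients $1/i$, $i\in\mathbb Z$.

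Now perform $0$-surgery along $\eta$. The result is $S^1\times S^2$, which we identify with the boundary of the Stein 1-handlebody $X_1=S^1\times D^3$. Let $\widetilde K\subset\partial X_1$ be the image of the knot, and let $L\subset\partial X_1$ be the core of the surgery solid torus. Sliding a strand over $\eta$ changes a crossing between that strand and the band. So the band can be made trivial, and $\widetilde K$ is an unknot in $\partial X_1$.

The exterior of $L$ is a solid torus. Hence attaching a 2-handle to $X_1$ along $L$ with any framing $m$ gives $D^4$. Here framings are measured from an arbitrary fixed one. Let $K_m\subset\partial D^4$ be the image of $\widetilde K$. Integral surgeries along $L$ are the $1/i$-surgeries along $\eta$, so the knots $K_m$ are the above pretzel knots, reindexed. Since $\widetilde K$ is null-homologous in the exterior of $L$, its Seifert framing in $\partial X_1$ is also the Seifert framing of every $K_m$.

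\begin{lemma}\label{lem:yasui}
Let $Q$ be a pattern such that $Q(U)$ is the unknot. For all sufficiently negative $m$, we have $\mtb(Q(K_m))=\msl(Q(K_m))=-1$.
\end{lemma}
\begin{proof}
The knot $Q(K_m)$ is the image of $Q(\widetilde K)$, which is an unknot in $\partial X_1$. It therefore bounds a disk in $X_1\subset D^4$, and Theorem~\ref{thm:adj} gives $tb+|r|\leq-1$ for all of its Legendrian representatives.

Isotope $Q(\widetilde K)$ in $\partial X_1$ to a Legendrian unknot with $tb=-1$, carrying $L$ along by an ambient isotopy. Then make $L$ Legendrian in the complement of this unknot. After stabilizing $L$, any sufficiently negative framing $m$ is one less than its contact framing. Attaching the 2-handle gives a Stein structure on $D^4$. The contact structure on its boundary is tight, hence standard \cite{E2}. We obtain a Legendrian representative of $Q(K_m)$. The spanning disk in $X_1$ induces the Seifert framing, so this representative has $tb=-1$. By the first paragraph it has $r=0$.
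\end{proof}

\subsection{Computation of the indices}
\begin{proof}[Proof of Theorem~\ref{thm:example}]
For $1\leq d\leq w$, let $P^{(d)}$ be the closure of the braid
\[
\beta_d=\sigma_1\cdots\sigma_{d-1}\,\sigma_d^{-1}\cdots\sigma_{w-1}^{-1},\qquad e(\beta_d)=2d-w-1 .
\]
Each $P^{(d)}(U)$ is the unknot, and $P^{(1)}$ is the $(w,-1)$-cable pattern. Let $K=K_m$ with $m$ sufficiently negative, and put $S_d=P^{(d)}(K)$. Lemma~\ref{lem:yasui}, applied to the core of $V$ and to the patterns $P^{(d)}$, gives
\[
\mtb(K)=\msl(K)=\mtb(S_d)=\msl(S_d)=-1 .
\]
By Theorem~\ref{thm:DP}, it follows that
\[
\msl(K^*)=1-2b(K),\qquad \mtb(K^*)=1-\alpha(K).
\]
Only finitely many knots have arc index below a given bound, so $\mtb(K_m^*)\to-\infty$ as $m\to-\infty$. We may therefore assume that every $\beta_d^{-1}\Delta^{2k}$ is a positive braid for $k=-\mtb(K^*)-1$. Lemma~\ref{lem:positive} gives
\[
\msl(S_d^*)=w\bigl(1-2b(K)\bigr)-(2d-w-1).
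\]
Adding $\msl(S_d)=-1$ and using Theorem~\ref{thm:DP} again, we obtain
\[
b(S_d)=w\bigl(b(K)-1\bigr)+d .
\]
This proves (1), and the part of (2) concerning the braid index.

For the arc index, put $t'=\mtb(K^*)<0$, and take $w$ Legendrian parallel copies of a representative of $K^*$ with $tb=t'$. Inserting the positive braid $(\sigma_1\cdots\sigma_{w-1})^{1-wt'}$ in the front diagram gives a representative of $S_1^*=C_{w,1}(K^*)$ with
\[
tb=w^2t'+(w-1)(1-wt')=wt'+w-1 .
\]
Hence
\[
\alpha(S_1)=1-\mtb(S_1^*)\leq 2-w(t'+1)=w\bigl(\alpha(K)-2\bigr)+2 .
\]
Theorem~\ref{thm:bound} gives the opposite inequality.
\end{proof}

\begin{remark}
The failure of Assertion~\ref{williams} does not depend on Section~\ref{sec:method}. Let $K$ be a non-trivial slice knot with $\msl(K)=\msl(C_{w,-1}(K))=-1$, such as the knots in \cite{Y} or in Lemma~\ref{lem:yasui}. Applying \eqref{eq:standard} to $C_{w,1}(K^*)$ and then using Theorem~\ref{thm:DP} already gives $b(C_{w,-1}(K))\leq w\,b(K)-(w-1)$. We have not tried to locate the step of \cite{W} which fails.
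\end{remark}

Schubert's inequality for the bridge number involves the wrapping number, that is, the least geometric intersection number of the pattern with a meridian disk. The adjunction inequality sees only the algebraic intersection number, so we leave the following question open.

\begin{question}\label{question}
Does $\alpha(S)-2\geq\nu\,(\alpha(K)-2)$ hold for every satellite $S$ with companion $K$ and wrapping number $\nu$?
\end{question}

\begin{thebibliography}{99}
\bibitem{AM} S.~Akbulut and R.~Matveyev, \textit{Exotic structures and adjunction inequality}, Turkish J. Math. \textbf{21} (1997).
\bibitem{Be} D.~Bennequin, \textit{Entrelacements et \'equations de Pfaff}, Ast\'erisque \textbf{107--108} (1983).
\bibitem{BM} J.~S.~Birman and W.~W.~Menasco, \textit{Special positions for essential tori in link complements}, Topology \textbf{33} (1994).
\bibitem{CEM} A.~Chakraborty, J.~B.~Etnyre and H.~Min, \textit{Cabling Legendrian and transverse knots}, J. Symplectic Geom. \textbf{20} (2022).
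\bibitem{CET} J.~Conway, J.~B.~Etnyre and B.~Tosun, \textit{Symplectic fillings, contact surgeries, and Lagrangian disks}, arXiv:1712.07287.
\bibitem{DP} I.~A.~Dynnikov and M.~V.~Prasolov, \textit{Bypasses for rectangular diagrams. A proof of the Jones conjecture and related questions}, Trans. Moscow Math. Soc. \textbf{74} (2013).
\bibitem{E1} Y.~Eliashberg, \textit{Topological characterization of Stein manifolds of dimension $>2$}, Internat. J. Math. \textbf{1} (1990).
\bibitem{E2} Y.~Eliashberg, \textit{Contact 3-manifolds twenty years since J.~Martinet's work}, Ann. Inst. Fourier \textbf{42} (1992).
\bibitem{EH1} J.~B.~Etnyre and K.~Honda, \textit{On connected sums and Legendrian knots}, Adv. Math. \textbf{179} (2003).
\bibitem{EH2} J.~B.~Etnyre and K.~Honda, \textit{Cabling and transverse simplicity}, Ann. of Math. \textbf{162} (2005).
\bibitem{FS} R.~Fintushel and R.~J.~Stern, \textit{Immersed spheres in 4-manifolds and the immersed Thom conjecture}, Turkish J. Math. \textbf{19} (1995).
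\bibitem{Gi} E.~Giroux, \textit{Structures de contact en dimension trois et bifurcations des feuilletages de surfaces}, Invent. Math. \textbf{141} (2000).
\bibitem{Go} R.~E.~Gompf, \textit{Handlebody construction of Stein surfaces}, Ann. of Math. \textbf{148} (1998).
\bibitem{Ho} K.~Honda, \textit{On the classification of tight contact structures I}, Geom. Topol. \textbf{4} (2000).
\bibitem{LaM} D.~J.~LaFountain and W.~W.~Menasco, \textit{Embedded annuli and Jones' conjecture}, Algebr. Geom. Topol. \textbf{14} (2014).
\bibitem{LT} H.~J.~Lee and H.~Takioka, \textit{On the arc index of cable links and Whitehead doubles}, J. Knot Theory Ramifications \textbf{25} (2016).
\bibitem{LM1} P.~Lisca and G.~Mati\'c, \textit{Tight contact structures and Seiberg--Witten invariants}, Invent. Math. \textbf{129} (1997).
\bibitem{LM2} P.~Lisca and G.~Mati\'c, \textit{Stein 4-manifolds with boundary and contact structures}, Topology Appl. \textbf{88} (1998).
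\bibitem{Mc} A.~McCullough, \textit{Legendrian large cables and new phenomenon for non-uniformly thick knots}, preprint (2018).
\bibitem{MST} J.~W.~Morgan, Z.~Szab\'o and C.~H.~Taubes, \textit{A product formula for the Seiberg--Witten invariants and the generalized Thom conjecture}, J. Differential Geom. \textbf{44} (1996).
\bibitem{Ng} K.~Y.~Ng, \textit{Essential tori in link complements}, J. Knot Theory Ramifications \textbf{7} (1998).
\bibitem{Nu} I.~J.~Nutt, \textit{Embedding knots and links in an open book III. On the braid index of satellite links}, Math. Proc. Cambridge Philos. Soc. \textbf{126} (1999).
\bibitem{OS} P.~Ozsv\'ath and Z.~Szab\'o, \textit{The symplectic Thom conjecture}, Ann. of Math. \textbf{151} (2000).
\bibitem{Sch} H.~Schubert, \textit{\"Uber eine numerische Knoteninvariante}, Math. Z. \textbf{61} (1954).
\bibitem{W} R.~F.~Williams, \textit{The braid index of generalized cables}, Pacific J. Math. \textbf{155} (1992).
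\bibitem{Y} K.~Yasui, \textit{Maximal Thurston--Bennequin number and reducible Legendrian surgery}, Compos. Math. \textbf{152} (2016).
\end{thebibliography}

\end{document}
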